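\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ho}{\widehat\omega}

\begin{document}
\title{Asymptotics and Cone Angle of Collapsing K\"ahler Ricci Flow on Conic Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a K\"ahler Ricci flow collapsing a conic bundle in finite time is asymptotically isometric to a shrinking soliton near each reduced fiber. The estimate has a polynomial rate and holds in one holomorphic chart, on a fixed neighborhood, up to the singular time. On surfaces it covers every fiber. It follows that the limit metric on the base is conical under the nodal fibers, with a universal transcendental angle.
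\end{abstract}
\tableofcontents

\section{Introduction}

Let $(M,\omega_0)$ be a compact K\"ahler manifold of dimension $n\geq2$, and suppose that the K\"ahler Ricci flow
\[
\partial_t\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0,
\]
becomes singular at a time $T<\infty$. The singularity is of Type~I if $(T-t)|\Rm|$ stays bounded. We study flows that collapse a family of curves. Thus we assume that there is a holomorphic surjection $p\colon M\to B$, with connected fibers $F_q$, onto a compact K\"ahler manifold of dimension $n-1$, such that
\begin{equation}\label{class}
[\omega_0]-2\pi Tc_1(M)=p^*[\omega_B].
\end{equation}
On a surface this holds whenever the volume tends to zero without extinction \cite{TZ}.

Song--Sz\'ekelyhidi--Weinkove \cite{SSW} studied such flows on projective bundles. Xu--Zhang \cite{XZa} proved the Type~I bound over the regular fibers of a surface, and Jian--Song \cite{JSa} proved it for $\PP^1$-bundles over projective manifolds. The singular fibers of a surface were then treated by Cifarelli--Conlon--Hallgren--Zhang \cite{CCHZ} and by Xu--Zhang \cite{XZb}. There the tangent flow is the BCCD shrinker of \cite{BCCD}. In all dimensions, Jian--Song \cite{JSb,JSc} obtained a Type~I bound for the scalar curvature, and Gromov--Hausdorff convergence to a space homeomorphic to the base.

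A tangent flow describes only the points within distance $O(\sqrt{T-t})$ of a fiber, and only up to diffeomorphisms that change with $t$. It does not determine the limit metric. For noncollapsing surfaces, Chen--Hallgren--Lavoyer \cite{CHL} closed this gap: in a fixed holomorphic gauge, the flow is modeled on the shrinker at the level of potentials. Their theorem concerns asymptotically conical shrinkers. The shrinkers that arise from collapse have curvature of order $(T-t)^{-1}$ at every point of their flow, so a further argument is needed.

Let $\beta=0.7766\ldots$ be the positive solution of
\begin{equation}\label{beta}
e^{1/(2\beta)}=\frac{4\beta-1}{4\beta-2}.
\end{equation}
It is transcendental by Lindemann's theorem. Our result for the limit of a surface is the following.

\begin{theorem}\label{surface}
Let $n=2$, assume \eqref{class}, and let $\mathcal D\subset B$ be the set of critical values of $p$. Then $\omega(t)\to p^*\omega_T$ as currents, where $\omega_T$ is a continuous K\"ahler metric on $B\setminus\mathcal D$ with cone angle $2\pi\beta$ at each point of $\mathcal D$. More precisely, in a suitable coordinate at such a point,
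\[
\omega_T=\bigl(1+O(|z|^\alpha)\bigr)\,\beta^2|z|^{2\beta-2}\sqrt{-1}\,dz\wedge d\bar z,
\]
where $\alpha>0$ is universal. The Gromov--Hausdorff limit of the flow is $(B,\omega_T)$.
\end{theorem}

This comes from an estimate valid in every dimension. Call $F_q$ a \emph{reduced conic fiber} if, over a neighborhood $U$ of $q$, the manifold $M$ is a family of conics in $U\times\PP^2$ and $F_q$ is smooth or a pair of distinct lines. On a surface all fibers are of this kind \cite[Lemma 2.1]{XZa}. Write $b=(z,\zeta)\in\CC\times\CC^{n-2}$. The two models are
\[
X_0=\{x_1x_2=x_0^2\},\qquad X_1=\{x_1x_2=zx_0^2\}\qquad\text{in }\CC^{n-1}\times\PP^2,
\]
with projection $\pi$ to $\CC^{n-1}$ and central fiber $E=\pi^{-1}(0)$. The first is the cylinder $\PP^1\times\CC^{n-1}$. The second is the product of the BCCD shrinker with $\CC^{n-2}$. Let $\ho(t)$, $t<0$, be the soliton flow, and put
\begin{equation}\label{rho}
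\rho=|z|^2+|\zeta|^2\ \text{ on }X_0,\qquad \rho=|z|^{2\beta}+|\zeta|^2\ \text{ on }X_1 .
\end{equation}
In \eqref{lambda} we attach to each model an eigenvalue $\lambda>1$ of its drift Laplacian. For the cylinder, $\lambda=2$.

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{class}, and let $F_q$ be a reduced conic fiber. Let $X=X_0$ if $F_q$ is smooth and $X=X_1$ if it is nodal. There are $r>0$ and a biholomorphism $\Psi$ from $\{\rho<r^2\}\subset X$ onto a neighborhood of $F_q$, with $\Psi(E)=F_q$, such that
\[
\Psi^*\omega(T+t)=\ho(t)+\ddb\varphi,\qquad |\varphi|\leq C(\rho+|t|)^{\lambda},
\]
and, for every $k\geq0$,
\begin{equation}\label{mainest}
\bigl|\widehat\nabla^k\ddb\varphi\bigr|_{\ho(t)}\leq C_k\,|t|^{-k/2}(\rho+|t|)^{\lambda-1}
\end{equation}
on all of $\{\rho<r^2\}\times[-r^2,0)$.
\end{theorem}

The case $k\leq2$ contains the Type~I bounds of \cite{XZa,CCHZ,XZb} for collapsing surfaces, and makes them exact.

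\begin{corollary}\label{cor}
Assume \eqref{class}.
\begin{enumerate}
\item[(i)] Over a compact set of smooth conic fibers, the bisectional curvature is bounded below, and
\[
R=\frac1{T-t}+O(1),\qquad |\Rm|=\frac{|\Rm_{X_0}|}{T-t}+O(1).
\]
\item[(ii)] Near a nodal fiber, $\omega(t)\to p^*\omega_T$ as currents, and in the chart of Theorem~\ref{main}
\[
(1-C\rho^{\lambda-1})\ddb\rho\leq\omega_T\leq(1+C\rho^{\lambda-1})\ddb\rho .
\]
Moreover $\sup_{F_q}\tr_{\omega_0}\omega(t)\geq c(T-t)^{1-1/\beta}\to\infty$.
\item[(iii)] If $n=2$, then $(T-t)\sup_M|\Rm|$ converges to $\sup_{X_1}|\Rm|$ when $p$ has a singular fiber, and to $|\Rm_{X_0}|$ otherwise.
\end{enumerate}
\end{corollary}

In particular the bound $\omega(t)\leq C\omega_0$, known for projective bundles \cite{SSW}, fails at every nodal fiber. The exponent $\lambda=2$ is optimal for smooth fibers: on the product of $\PP^1$ with a hyperbolic curve, $R-(T-t)^{-1}$ does not tend to zero. We do not prove that $\lambda$ is optimal for nodal fibers. We also do not treat double lines or fibers of higher dimension, which occur only when $n\geq3$.

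\paragraph{Outline of the proof of Main Theorem}
There are three steps. First we find one scale at which the potential is small in a holomorphic chart. For $n\geq3$ this needs a Type~I bound near nodal fibers. We deduce it from \cite{JSb} and a symplectic form of the counting argument of \cite{CCHZ}.

Next we improve the potential from scale to scale, modulo pluriharmonic functions and holomorphic vector fields. This scheme is due to Chiu--Sz\'ekelyhidi \cite{CS} for K\"ahler cones; see also \cite{HS,CHL}. A barrier carries the estimate up to the singular time.

The resulting bound on $\varphi$ gives a small error in the metric only where $|t|\gg\rho^\lambda$. In the remaining region the fibers are too thin for interior estimates. There we compare the flow and the model with two separate cylinders, and show by an energy estimate that these cylinders agree to the required order.

\section{Preliminaries}

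From now on the singular time is shifted to $0$, and $\tau=-t$. We write $\Delta=\tr_\omega\ddb$ and $R=\tr_\omega\Ric$.

\subsection{Conic bundles and collapsing fibers}

Near a reduced conic fiber, completing the square puts $M$ in the form $x_1x_2=d(b)x_0^2$. Since $M$ is smooth, $d$ is either a unit or a coordinate. Hence $M$ is isomorphic to $X_0$ or $X_1$ over a neighborhood of the closed unit polydisc. In this chart let $V_j=\partial/\partial\zeta_j$.

We use the following results of Jian--Song, see \cite[Theorem 1.1]{JSb} and \cite[Propositions 2.1, 3.1, Theorem 1.3]{JSc}. For some $N\geq1$,
\begin{equation}\label{JS}
c\,p^*\omega_B\leq\omega(t)\leq C\tau^{-N}\omega_0,\qquad |R|\leq C/\tau .
\end{equation}
Moreover, the rescalings $\tau_i^{-1}\omega(\tau_it)$, based at a fixed point and with $\tau_i\to0$, subconverge to the flow of a possibly singular K\"ahler Ricci shrinker. The convergence is smooth on its regular part.

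\begin{lemma}\label{vector}
We have $|V_j|_{\omega(t)}\leq C$ on $\{|b|\leq\frac12\}$.
\end{lemma}
\begin{proof}
Since $V_j$ is holomorphic, $(\partial_t-\Delta)|V_j|^2\leq0$. By \eqref{JS}, the gradient and Laplacian of $|b|^2$ are bounded. So for large $A$,
\[
G=\int_1^\infty s^{2N-1}\exp\bigl(s(|b|^2-1)+As^2t\bigr)\,ds
\]
is a positive supersolution. It is at least $c\tau^{-N}$ on $|b|=1$ and is bounded on $|b|\leq\frac12$. The maximum principle and \eqref{JS} give $|V_j|^2\leq CG$.
\end{proof}

\subsection{K\"ahler Ricci shrinkers}

\subsubsection{The soliton flow}

Let $(X,\omega_X,f)$ be a complete noncompact K\"ahler Ricci shrinker with bounded curvature. Thus $\Ric+\ddb f=\omega_X$, and $\xi=\nabla^{1,0}f$ is holomorphic. Normalize $f$ by $R+|\partial f|^2=f$. Then $R\geq0$ and $X$ has bounded geometry. The function $f$ grows quadratically, and volume grows at most polynomially \cite{CZ}.

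Let $\Phi_r$ be the flow of $\xi+\bar\xi$ at time $\log r$, and set
\[
\ho(t)=\tau\,\Phi_{1/\sqrt\tau}^*\,\omega_X,\qquad u=\tau f\circ\Phi_{1/\sqrt\tau},\qquad \Box=\partial_t-\Delta_{\ho(t)} .
\]
The soliton equations give
\begin{equation}\label{u}
\partial_tu=-\tau R_{\ho},\qquad |\partial u|^2\leq u,\qquad \ddb u=\ho-\tau\Ric(\ho).
\end{equation}
So $u$ decreases to a continuous proper function $\rho\geq0$, with
\[
\rho\leq u\leq\rho+C\tau,\qquad \rho\circ\Phi_r=r^2\rho.
\]
Since $\log(\ho^n/\omega_X^n)=O(|\log\tau|)$, we have $\tau\Ric(\ho)\to0$ as currents. Hence $\ho(t)\to\ddb\rho$. Put
\[
E=\{\rho=0\},\qquad\Omega_r=\{\rho<r^2\},\qquad P_r=\Omega_r\times[-r^2,0).
\]

\begin{lemma}\label{angle}
For $X_0$ and $X_1$, this function $\rho$ is given by \eqref{rho}, after rescaling $z$.
\end{lemma}
\begin{proof}
Only the BCCD surface needs proof. Its metric is toric. The function $\rho$ is torus invariant, and it is constant on the fibers because it is plurisubharmonic. If $\xi z=az$, homogeneity gives $\rho=c|z|^{2/a}$.

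The field $\xi$ is the critical point of the weighted volume of the anticanonical polyhedron \cite{CCD,BCCD}. Choose moment coordinates $(x,y)$ in which $z$, $x_1/x_0$, $x_2/x_0$ have weights $(1,0)$, $(\frac12,1)$, $(\frac12,-1)$. The polyhedron is $\{|y|\leq1,\ x\geq-1+|y|/2\}$. By symmetry $\xi=(a,0)$, and $a$ is the critical point of the strictly convex function
\[
\iint e^{-ax}\,dx\,dy=4a^{-2}\bigl(e^a-e^{a/2}\bigr).
\]
Thus $e^{a/2}=(4-a)/(4-2a)$, which is \eqref{beta} with $\beta=1/a$.
\end{proof}

\subsubsection{The drift Laplacian}

The operator $L=\Delta-\frac12(\xi+\bar\xi)$ is self-adjoint on $L^2(e^{-f}\omega_X^n)$ and has discrete spectrum \cite{HN}. Denote the norm of this space by $\|\cdot\|$. The operator $\Lambda=\frac12(\xi-\bar\xi)$ is $\sqrt{-1}$ times a Killing field preserving $f$. So there is a basis of joint eigenfunctions
\[
-Le=\nu e,\qquad\Lambda e=\mu e,\qquad \nu,\mu\in\mathbb R.
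\]
Conjugation changes the sign of $\mu$. Set $\hat e=\tau^\nu e\circ\Phi_{1/\sqrt\tau}$, so that $\Box\hat e=0$, and set $Z_e=\nabla^{1,0}e$.

\begin{lemma}\label{spec}
We have $|\hat e|\leq C(\rho+\tau)^\nu$. Either $\nu-\mu=0$, and then $\hat e=e$ is holomorphic, or $\nu-\mu\geq1$. If $\nu-\mu=1$, then $Z_e$ is holomorphic, $\Phi_r^*Z_e=r^{2\nu-2}Z_e$, and $\nabla^{1,0}_{\ho(t)}\hat e=Z_e$ for all $t$.
\end{lemma}
\begin{proof}
We have $Lf=n-f$. Hence $G=f^\nu-Af^{\nu-1}$ is positive and satisfies $(L+\nu)G\leq0$ on $\{f\geq K\}$, for large $A$ and then large $K$. Choose $C$ with $|e|\leq CG$ on $\{f=K\}$. Let $w=(\re e-CG)_+$ on $\{f>K\}$, extended by zero. Then $\|\partial w\|^2\leq\nu\|w\|^2$. Integrating $Lf=n-f$ against $w^2$ gives
\[
\|\sqrt f\,w\|^2\leq2n\|w\|^2+4\|\partial w\|^2.
\]
So $w=0$ if $K>2n+4\nu$. The same applies to $-e$ and $\pm\sqrt{-1}e$, which proves the growth bound.

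The weighted operator $\bar\partial^*\bar\partial$ equals $-L-\Lambda$. Futaki's Bochner formula \cite{Fut} therefore reads
\[
(\nu-\mu-1)\|\bar\partial e\|^2=\|\bar\partial Z_e\|^2 .
\]
This gives the alternative. If $Z_e$ is holomorphic, then $[\Lambda,Z_e]=\mu Z_e$ becomes $[\xi+\bar\xi,Z_e]=2\mu Z_e$, and the last two claims follow.
\end{proof}

Define
\begin{equation}\label{lambda}
\lambda=\min\{\nu:\ \nu-|\mu|>1\}>1 .
\end{equation}
The set is nonempty, since infinitely many eigenfunctions have $\mu=0$. On $X_0$, the eigenfunctions are products of a spherical harmonic of degree $l$ and a Hermite polynomial of bidegree $(i,j)$. They have $\nu-|\mu|=l(l+1)/2+\min(i,j)$, and so $\lambda=2$.

Let $\mathcal E$ be the span of the joint eigenfunctions with $\mu\geq0$ and $\nu<\lambda$. Fix a norm on it, and extend $\hat e$ and $Z_e$ linearly. We will use three facts:
\begin{itemize}
\item each $Z_e$, $e\in\mathcal E$, is holomorphic;
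\item the components of $e\in\mathcal E$ with $\nu<1$ are holomorphic;
\item $\re\mathcal E$ contains all real eigenfunctions with $\nu<\lambda$.
\end{itemize}

\subsubsection{Local estimates}

By a \emph{solution} we mean a smooth function $\varphi$ with
\begin{equation}\label{MA}
\partial_t\varphi=\log\frac{(\ho+\ddb\varphi)^n}{\ho^n},\qquad\ho+\ddb\varphi>0 .
\end{equation}
We call $w$ \emph{caloric} if $\Box w=0$. Both classes are preserved by the scaling $\varphi_r(x,t)=r^{-2}\varphi(\Phi_rx,r^2t)$.

\begin{lemma}\label{local}
Let $0<c\leq1$ and $Q=B_{\ho(t)}(x,c\sqrt\tau)\times[t-c^2\tau,t]$. The following hold with constants depending on $X$ and $c$.
\begin{enumerate}
\item[(a)] If $w$ is caloric on $Q$, or is a solution with $|w|\leq\epsilon(c)\tau$ on $Q$, then
\[
|\widehat\nabla^kw|(x,t)\leq C_k\tau^{-k/2}\Bigl(\fint_Qw^2\Bigr)^{1/2}.
\]
\item[(b)] If $\omega$ is a K\"ahler Ricci flow on $Q$ with $\frac12\ho\leq\omega\leq2\ho$, the same inequality holds for $w=\omega-\ho$.
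\end{enumerate}
\end{lemma}
\begin{proof}
Scale to $\tau=1$ and use holomorphic coordinates with uniform bounds. In (a) we apply the parabolic version \cite[Theorem 1.1]{Wang} of Savin's small perturbation theorem \cite{Sav}. It says that a solution with small sup norm has, in the interior, small Hessian and bounded $C^{2,\alpha}$ norm. Then \eqref{MA} is a linear uniformly parabolic equation for $w$, and the linear interior estimates apply. In (b), all derivatives of $\omega$ are bounded in the interior by \cite{ShW}. So $\omega-\ho$ solves a linear parabolic system with smoothly bounded coefficients.
\end{proof}

These estimates degenerate as $\tau\to0$. The next one does not.

\begin{lemma}\label{barrier}
Let $w$ be defined on $P_2$, and let $m=\sup_{P_2}|w|$. Suppose that $w$ is caloric, or that it is a solution and $m$ is small. Then for all small $\delta>0$,
\[
\sup_{\Omega_1\times[-\delta,0)}|w|\leq\sup_{\Omega_{3/2}}|w(\cdot,-\delta)|+C\delta m .
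\]
\end{lemma}
\begin{proof}
Let $\chi\geq0$ be smooth, with $\chi=0$ on $[0,\frac32]$ and $\chi=1$ on $[2,\infty)$. By \eqref{u}, both $\partial_t\chi(u)$ and $|\ddb\chi(u)|_{\ho}$ are bounded. Put
\[
G=\sup_{\Omega_{3/2}}|w(\cdot,-\delta)|+m\chi(u)+Cm(t+\delta).
\]
For large $C$, the function $G$ is a strict supersolution and $-G$ is a strict subsolution of either equation. We have $|w|\leq G$ on the parabolic boundary of $\Omega_{3/2}\times[-\delta,0)$, and hence inside. Finally, $\chi(u)=0$ on $\Omega_1$ when $\delta$ is small.
\end{proof}

\section{K\"ahler Ricci flow with collapsing fibers}

\subsection{Tangent flow and holomorphic charts}

We begin by excluding Ricci-flat bubbles. The count that ends the next proof is the one used in \cite{CCHZ}.

\begin{lemma}\label{ALE}
Let $S$ be the part of the two-dimensional $X_0$ or $X_1$ over $\{|z|<1\}$, and let $S'$ be the part over $\{|z|<\frac34\}$. Let $\omega_i$ be K\"ahler forms on $S$ whose classes are multiples of $c_1(S)$. Then no nonflat Ricci-flat K\"ahler ALE surface $W$ is a smooth pointed limit of $(S',\omega_i)$.
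\end{lemma}
\begin{proof}
By the classification in \cite{Kro,Suv}, there are two cases. Either $W$ contains a sphere of square $-2$, or $W$ is a rational homology ball whose group at infinity is $\Gamma=\frac1{m^2}(1,ml-1)$, with $m\geq2$ and $\gcd(m,l)=1$. All squares in $H_2(S,\mathbb Z)$ have the form $-j^2$, so the first case is impossible. In the second case, the minimal resolution of $\CC^2/\Gamma$ contains a Wahl chain $C_1,\dots,C_\ell$. Such a chain satisfies $\sum(3+C_j^2)=-1$.

Embed $S$ in the one-point blow-up $\bar S$ of (elliptic curve)$\times\PP^1$. On $S$ write $\omega_i=\vartheta+\ddb\phi$, with $\vartheta$ K\"ahler on $\bar S$. Multiply $\phi$ by a cutoff function on the base, and add a large semipositive form from the base which vanishes over $|z|\leq\frac34$. This extends $\omega_i|_{S'}$ to a K\"ahler form on $\bar S$.

For large $i$, a large compact domain of $W$ embeds in $S'$. On a collar of its boundary, the rescaled form is close to the flat form on an annulus in $\CC^2/\Gamma$. The collar has no real $H^2$. So by cutting off a small primitive, we make the form exactly flat on a smaller collar, keeping it symplectic. Now replace the domain by the minimal resolution, with a K\"ahler form that is flat near the collar.

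The result is a closed symplectic manifold with $b_1=2$ and $b_2=3+\ell$. It contains the chain, and also a symplectic sphere of square zero. By McDuff's theorem \cite{McD}, it is a blown-up sphere bundle over a torus. Let $F$ be its fiber class, and choose a tamed $J$ that makes the chain holomorphic. By \cite{Zha,LZ}, there is a unique $J$-subvariety of class $F$ through each point. It is a connected tree of smooth rational curves orthogonal to $F$, and every rational curve is a component of such a subvariety. So the chain lies in one of them, say $\Theta$, which must be reducible.

By Zariski's lemma, the components of $\Theta$ are linearly independent in $F^\perp$. Hence there are at most $\ell+2$ of them. They all have negative square, so
\[
\sum_{C\subset\Theta}(3+C^2)\leq-1+2+2=3 .
\]
On the other hand, realize the tree in a complex surface by plumbing. Since $F\cdot C=0$ and $K\cdot F=-2$, adjunction provides a $(-1)$-curve as long as there is more than one component. Contracting these curves, we see that $\Theta$ arises from a smooth rational curve of square zero by blow-ups. The sum starts at $3$. It increases by $1$ when a smooth point of the reduced curve is blown up, as happens at the first step. It is unchanged when a node is blown up. So it is at least $4$, a contradiction.
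\end{proof}

\begin{proposition}\label{typeI}
We have $|\Rm|\leq C/\tau$ on a neighborhood of a reduced conic fiber.
\end{proposition}
\begin{proof}
For $n=2$ this is \cite{XZa,CCHZ,XZb}. Let $n\geq3$ and $d=\frac12-|b|$. Suppose that $|\Rm|\min(\tau,d^2)$ is unbounded on $\{d>0\}$. Let $(x_i,t_i)$ maximize it over $t\leq-1/i$, and put $Q_i=|\Rm|(x_i,t_i)$. Then $|\Rm|\leq4Q_i$ wherever $d\geq d(x_i)/2$ and $t\leq t_i$. Also $Q_i|t_i|\to\infty$ and $Q_id(x_i)^2\to\infty$.

Rescale by $Q_i$. By \eqref{JS} and Perelman's noncollapsing theorem \cite{Per}, a subsequence converges to a complete nonflat flow with $R=0$ and Euclidean volume growth. The limit is thus a Ricci-flat K\"ahler manifold $W$.

By \eqref{JS} and Lemma~\ref{vector}, the quantities $Q_i^{1/2}(\zeta_j-\zeta_j(x_i))$ and $Q_i^{-1/2}V_j$ subconverge. Their limits $\zeta_j$ and $V_j$ are holomorphic, $|d\zeta_j|$ and $|V_j|$ are bounded, and $V_j\zeta_l=\delta_{jl}$. Let $\mathcal Y$ be the complex span of the $V_j$ and the $\nabla^{1,0}\bar\zeta_j$. Each $Y\in\mathcal Y$ is bounded and satisfies $\nabla^*\nabla Y=0$, so $|Y|^2$ is subharmonic. By \cite{Li}, its average on a ball of radius $r$ tends to $\sup|Y|^2$ as $r\to\infty$. The cutoff functions of \cite{CC} then give $r^2\fint|\nabla Y|^2\to0$ on these balls.

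Thus $\mathcal Y$ injects into the parallel fields on the regular part of a tangent cone at infinity. The singular set of this cone has codimension at least four \cite{CN}. A real parallel field $Y$ on the regular part is the gradient of $\langle Y,r\partial_r\rangle$. This function is harmonic of degree one, so it splits the cone. If $\dim\mathcal Y\geq n-1$, the cone splits off $\mathbb R^{2n-2}$ and is therefore Euclidean. Then $W$ is flat, which is false.

So $\dim\mathcal Y=n-2$. The two families spanning $\mathcal Y$ are then bases, and they are dual to each other at every point. Hence every $|Y|$ is constant and every $Y$ is parallel. It follows that $W=W'\times\CC^{n-2}$ with $W'=\{\zeta=0\}$. The surface $W'$ is nonflat and Ricci-flat with Euclidean volume growth, so it is ALE \cite{CN,BKN}. It is a smooth limit of the slices $\{\zeta=\zeta(x_i)\}$. This contradicts Lemma~\ref{ALE}.
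\end{proof}

\begin{proposition}\label{chart}
Let $F_q$ and $X$ be as in Theorem~\ref{main}, and let $\epsilon>0$. There are $r>0$ and a holomorphic embedding $\Psi\colon\Omega_r\to M$, with $\Psi(E)=F_q$, such that
\[
\Psi^*\omega=\ho+\ddb\varphi
\]
for a solution $\varphi$ with $|\varphi|\leq\epsilon r^2$ on $P_r$.

The same holds, with $X=X_0$, for the soliton flow of $X_1$ at the fiber $F^*=\pi^{-1}(1,0)$. In this case the image of $\Psi$ lies in $\Omega_2\subset X_1$.
\end{proposition}
\begin{proof}
\emph{Step 1: the limit.} Let $\omega_i(t)=\tau_i^{-1}\omega(\tau_it)$ with $\tau_i\to0$, based at a point of $F_q$. By Proposition~\ref{typeI} and \cite{JSc}, a subsequence converges smoothly to the flow of a shrinker $X'$ with bounded curvature. The functions $\tau_i^{-1/2}\zeta_j$ converge to holomorphic functions whose differentials are bounded and uniformly independent, by \eqref{JS} and Lemma~\ref{vector}. By the splitting lemma \cite[Lemma 2.6]{XZa} and its proof, these differentials are parallel and $X'=Z\times\CC^{n-2}$. The surface $Z$ is a limit of the slices $\{\zeta=0\}$, so it is noncompact.

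The fibers of $p$ near $F_q$ are connected and have area $4\pi$ for $\omega_i(-1)$. By the monotonicity formula they have bounded diameter, so they subconverge to compact curves. Hence $Z$ is covered by compact curves. A noncompact K\"ahler shrinking surface of bounded curvature is the Gaussian, the FIK shrinker, the cylinder or the BCCD shrinker \cite{CCD,BCCD}. Only the last two are covered by compact curves. So $X'$ is $X_0$ or $X_1$.

For the last assertion of the proposition it suffices to take $n=2$. There the limit is a noncompact shrinker by \cite{Nab,EMT}, and the same argument applies.

\emph{Step 2: the chart.} Regard $J_M$ and $\omega_i$ as structures $J_i\to J$ and $\omega_i\to\ho$ on compact subsets of $X'$. A limit of fibers of $p$ is connected, so it lies in a fiber of $\pi$. If that fiber is smooth, comparing areas shows that the limit is the fiber with multiplicity one. The fibers of $p$ are homologous to each other, so the same holds for a nodal fiber.

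The section $[0:1:0]$ of $\pi$ lies in the chart $\{x_1\neq0\}\cong\CC^n$. On large balls in this chart, H\"ormander's estimate corrects the coordinates to $J_i$-holomorphic ones, with errors tending to zero. This gives $J_i$-holomorphic hypersurfaces converging to the section. Each nearby fiber of $p$ meets such a hypersurface once. We thus obtain coordinates on the base of $p$, that is, $J_i$-holomorphic maps $b_i\to\pi$ whose level sets are the fibers of $p$.

Fix a large $K$. The K\"ahler manifold $\{|b_i|<K\}$ is weakly pseudoconvex. On it, the metric $e^{-f}\omega_i(-1)^n$ on the anticanonical bundle has curvature at least $\frac12\omega_i(-1)$. The $L^2$ estimate \cite{Dem} corrects the anticanonical sections $x_0,x_1,x_2$ to $J_i$-holomorphic sections converging to them. Together with $b_i$, these embed $\{|b_i|<K/2\}$ as a family of conics whose equation converges to that of $X'$.

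Complete the square by linear changes of $x$ that are holomorphic in $b$ and tend to the identity. The equation becomes $x_1x_2=d_i(b)x_0^2$, with $d_i\to1$ or $d_i\to z$. In the first case rescale $x_0$. In the second case use $(d_i,\zeta)$ as coordinates on the base. We obtain holomorphic embeddings $\Psi_i$ of large domains of $X'$ into $M$, with $\Psi_i^*\omega_i\to\ho$ smoothly on compact subsets of $X'\times(-\infty,0)$.

The images contain $F_q$, and they shrink to $F_q$ by \eqref{JS}. For $F^*$ we use instead that $\sqrt u$ is Lipschitz, so that $\rho\to1$ on the images. Hence $X'$ has a nodal fiber exactly when $F_q$ is nodal, that is, $X'=X$. After a bounded translation in the flat directions, $\Psi_i(E)=F_q$.

\emph{Step 3: the potential.} The form $\Psi_i^*\omega_i(-1)-\ho(-1)$ has zero periods on the components of $E$, so it is exact on $\Omega_2$. Since $H^1(\Omega_2,\mathcal O)=0$, the open mapping theorem writes it as $\ddb\phi_i$, with $\phi_i\to0$ locally smoothly. Then
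\[
\varphi_i(t)=\phi_i+\int_{-1}^t\log\frac{(\Psi_i^*\omega_i)^n}{\ho^n}\,dt'
\]
is a solution, and $\Psi_i^*\omega_i=\ho+\ddb\varphi_i$. Both flows satisfy $|R|\leq C/\tau$, so the integrand is bounded by $C(1+|\log\tau|)$. By dominated convergence, $\varphi_i\to0$ uniformly on $P_1$. Take $r=\sqrt{\tau_i}$ and $\Psi=\Psi_i\circ\Phi_{1/r}$ for large $i$.
\end{proof}

\subsection{Decay of the potential}

In this subsection $X$ is any complete noncompact K\"ahler Ricci shrinker with bounded curvature. Fix $\gamma<\lambda$ such that $2\gamma-1>\lambda$ and $-L$ has no eigenvalue in $[\gamma,\lambda)$. In particular $\gamma>1$.

For a function $w$ on spacetime, put $s=-\log\tau$ and $W(s)=w(\Phi_{\sqrt\tau}\,\cdot,-\tau)$. Then
\begin{equation}\label{W}
\partial_sW=LW+F,\qquad F=\tau(\Box w)(\Phi_{\sqrt\tau}\,\cdot,-\tau).
\end{equation}
Let $\chi$ be a cutoff function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $0<\kappa<1$, the derivatives of $\chi(u/\tau^\kappa)$ are supported where $f\circ\Phi_{1/\sqrt\tau}\geq\frac12\tau^{\kappa-1}$. Because of the weight $e^{-f}$, the terms containing them contribute less than any power of $\tau$ to the norms below.

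\begin{lemma}\label{decay}
\leavevmode
\begin{enumerate}
\item[(a)] Let $v$ be caloric on $P_1$, with $|v|\leq1$. There is $e\in\mathcal E$ with $|e|\leq C$ and $|v+\re\hat e|\leq C(\rho+\tau)^\lambda$.
\item[(b)] Let $v$ be a solution on $P_{1/2}$, with $|v|\leq A(\rho+\tau)^\gamma$ and $A$ small. Then $|v|\leq CA(\rho+\tau)^\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a) put $A=1$. Choose $\gamma'<\gamma$ with the same properties as $\gamma$. For small $\tau$ let $w=\chi(u/\tau^{\gamma'/\gamma})v$. In case (b) we have $|v|\leq CA\tau^{\gamma'}$ near the support of $w$. By Lemma~\ref{local}(a), $|\Box v|\leq C|\ddb v|^2\leq CA\tau^{2\gamma'-2}$ there. So in both cases
\[
\|F\|\leq CA\tau^{2\gamma'-1},\qquad 2\gamma'-1>\lambda.
\]

Expand \eqref{W} in eigenfunctions. If $\nu<\lambda$, the coefficient of $e^{\nu s}W$ converges, with error $O(A\tau^{\lambda-\nu})$. By Duhamel's formula the remaining part of $W$ has norm $O(A\tau^\lambda)$. So there is $e\in\mathcal E$, with $|e|\leq CA$, such that the rescaling of $w+\re\hat e$ has norm at most $CA\tau^\lambda$. In case (b) we also have $\|W\|\leq CA\tau^{\gamma'}$. This forces $\re\hat e=0$.

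Let $m(r)=\sup_{P_r}|v+\re\hat e|$, which is finite by Lemma~\ref{spec}. Fix a small $\delta$. For small $r$, the $L^2$ bound and Lemma~\ref{local}(a) give
\[
|v+\re\hat e|\leq C_\delta Ar^{2\lambda}\quad\text{on }\Omega_{3r/2}\times[-r^2,-\delta r^2].
\]
Lemma~\ref{barrier} at scale $r$ then gives $m(r)\leq C_\delta Ar^{2\lambda}+C\delta\,m(2r)$. Choose $\delta$ with $C\delta\leq2^{-2\lambda-1}$ and iterate.
\end{proof}

\begin{proposition}\label{tip}
There are $\epsilon_1,C>0$ with the following property. Let $\varphi$ be a solution with $|\varphi|\leq\epsilon\leq\epsilon_1$ on $P_1$. Then there are a holomorphic embedding $\sigma\colon\Omega_{1/2}\to\Omega_1$ with $\sigma(E)=E$, and a solution $\varphi'$ on $P_{1/2}$, such that
\[
\sigma^*(\ho+\ddb\varphi)=\ho+\ddb\varphi',\qquad|\varphi'|\leq C\epsilon(\rho+\tau)^\lambda .
\]
There is also a pluriharmonic function $h$, independent of $t$, such that
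\begin{equation}\label{quad}
|\varphi-h|\leq C\epsilon(\rho+\tau)\quad\text{on }P_{1/4}.
\end{equation}
\end{proposition}
\begin{proof}
For small $e\in\mathcal E$, let $\sigma_e^\varsigma$, $0\leq\varsigma\leq1$, be the flow of $\re Z_e$. Define
\[
e\cdot\varphi=\varphi\circ\sigma_e^1+\int_0^1\re\hat e\circ\sigma_e^\varsigma\,d\varsigma .
\]
By Lemma~\ref{spec}, $\mathcal L_{\re Z_e}\ho=\ddb\re\hat e$, and $\hat e$ is caloric. So $e\cdot\varphi$ is a solution, and it is a potential for $(\sigma_e^1)^*(\ho+\ddb\varphi)$. If $e_r$ denotes the result of multiplying the $\nu$-component of $e$ by $r^{2\nu-2}$, then $(e\cdot\varphi)_r=e_r\cdot\varphi_r$.

We claim that there is $\theta\in(0,\frac18)$ such that, if $\epsilon_1$ is small, some $e$ with $|e|\leq C\epsilon$ satisfies
\begin{equation}\label{step}
|e\cdot\varphi|\leq\epsilon\theta^{2\gamma}\quad\text{on }P_\theta.
\end{equation}
Take any sequence of solutions with $|\varphi_i|\leq\epsilon_i\to0$. By Lemma~\ref{local}(a), $\varphi_i/\epsilon_i$ subconverges locally smoothly to a caloric function $v$ with $|v|\leq1$. Let $e$ be given by Lemma~\ref{decay}(a). The solutions $(\epsilon_ie)\cdot\varphi_i$ are bounded by $C\epsilon_i$ on $P_{1/2}$. After division by $\epsilon_i$, they converge locally uniformly to $v+\re\hat e$. Apply Lemma~\ref{barrier} at scale $\theta$, let $i\to\infty$, and then let $\delta\to0$. This gives
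\[
\limsup_i\ \epsilon_i^{-1}\sup_{P_\theta}|(\epsilon_ie)\cdot\varphi_i|\leq C\theta^{2\lambda},
\]
where $C$ depends only on $X$. Choosing $\theta$ with $C\theta^{2\lambda}<\theta^{2\gamma}$ proves the claim.

Iterate \eqref{step} at the scales $r_k=\theta^k$, starting from $\varphi_0=\varphi$. We obtain $e_k\in\mathcal E$ and $\varphi_{k+1}=e_k\cdot\varphi_k$ with
\[
|\varphi_k|\leq\epsilon r_k^{2\gamma}\ \text{ on }P_{r_k},\qquad|(e_k)_{r_k}|\leq C\epsilon r_k^{2\gamma-2}.
\]
All eigenvalues occurring in $\mathcal E$ are smaller than $\gamma$. Summing a geometric series therefore gives, for every $j$,
\begin{equation}\label{sum}
\sum_{k\geq j}|(e_k)_{r_j}|\leq C\epsilon r_j^{2\gamma-2}.
\end{equation}
The case $j=0$ shows that $\sigma_{e_0}^1\circ\dots\circ\sigma_{e_k}^1$ converges on $\Omega_{1/2}$ to an embedding $\sigma$. It also shows that $\varphi_k$ converges on $P_{1/2}$ to a solution $\varphi'$. For general $j$, \eqref{sum} and Lemma~\ref{spec} give $|\varphi'|\leq C\epsilon r_j^{2\gamma}$ on $P_{r_j/2}$. Lemma~\ref{decay}(b) raises the exponent from $\gamma$ to $\lambda$.

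Only components with $\nu\geq1$ contribute to the $Z_{e_k}$. So the conjugates $\Phi_r^{-1}\sigma\Phi_r$ are uniformly close to the identity for $r\leq1$, and the same holds for all partial compositions. Hence these maps change $\rho$ by at most a bounded factor, and they preserve $E$.

Finally, $\varphi'-\varphi\circ\sigma$ is a sum of integrals of the $\re\hat e_k$ composed with such maps. The components with $\nu<1$ contribute a pluriharmonic function independent of $t$. The others contribute $O(\epsilon(\rho+\tau))$. Composing with $\sigma^{-1}$ gives \eqref{quad}.
\end{proof}

\subsection{The collapsing region}

Lemma~\ref{local}(a) loses a factor $\tau^{-1}$ in passing from the potential to the metric. For our two models this loss can be removed.

\begin{proposition}\label{lip}
Let $X=X_0$ or $X_1$. There are $\epsilon_2,c,C>0$ such that every solution with $|\varphi|\leq\epsilon\leq\epsilon_2$ on $P_1$ satisfies
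\[
|\ddb\varphi|_{\ho}\leq C\epsilon\quad\text{on }P_c.
\]
Consequently the solution $\varphi'$ of Proposition~\ref{tip} satisfies \eqref{mainest} on some $P_r$, with $r$ and $C_k$ depending only on $X$.
\end{proposition}
\begin{proof}
For either model, the second assertion follows from the first. Indeed $|\varphi'_r|\leq Cr^{2\lambda-2}$ on $P_1$. Taking $r$ comparable to $\sqrt{\rho+\tau}$ gives \eqref{mainest} for $k=0$, and Lemma~\ref{local}(b) gives it for $k\geq1$.

\emph{Step 1: reduction to one fiber.} Let $(x,t)\in P_c$. Translate so that the flat coordinates of $x$ vanish, and apply Proposition~\ref{tip} at scale $\frac12$. Subtracting $h$, we may assume $|\varphi|\leq C\epsilon(\rho+\tau)$. If $\rho(x)\leq\tau$, Lemma~\ref{local}(a) gives the estimate at $(x,t)$. On $X_0$ we have $\rho(x)=0$ after the translation. So the proposition is proved for $X_0$.

Now let $X=X_1$ and $\rho(x)>\tau$. Scale and rotate so that $x\in F^*$. Then $\tau<1$, and $|\varphi|\leq\eta:=C\epsilon$ on $P_4$. Denote the soliton flow of $X_1$ by $\omega'$, and put $\omega=\omega'+\ddb\varphi$. We must show that $|\omega-\omega'|\leq C\eta$ on $F^*$. For a large fixed $A$, Lemma~\ref{local}(a) gives
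\begin{equation}\label{crude}
|\nabla^k\varphi|\leq C_k\eta\tau^{-k/2}\quad\text{on }\Omega_2,\text{ for }A\eta\leq\tau\leq2.
\end{equation}
This settles the case where $\tau$ is bounded below.

Apply Proposition~\ref{chart} to $\omega'$ at $F^*$, and then Proposition~\ref{tip} and the case of $X_0$. This gives a chart around $F^*$, independent of $\varphi$, in which $\omega'$ differs from the cylinder flow by $O(\rho+\tau)$. Its potential in this chart is $O((\rho+\tau)^2)$. Here and in the rest of the proof, $\rho,u,\Box,L$ refer to the cylinder.

\emph{Step 2: the range $A\eta\leq\tau\leq\tau_0$.} Here $\tau_0$ is small and fixed. By \eqref{crude} and the equation $\partial_t\varphi=\log(\omega^n/\omega'^n)$, we have on $\{u\leq\sqrt\tau\}$
\[
|\Box\varphi|\leq\kappa\,|\ddb\varphi|,\qquad\kappa=C\bigl(\sqrt\tau+\eta/\tau\bigr).
\]
If $A$ is large and $\tau_0$ is small, then $\kappa$ is small. Moreover $\int\kappa\,ds\leq C$ over this range, independently of $\eta$.

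Apply \eqref{W} to $w=\chi(u/\sqrt\tau)\varphi$. Let $W_+$ be the projection of $W$ to the eigenvalues $\nu\geq1$. The difference $W-W_+$ is pluriharmonic. So the weighted Bochner formula gives $\|\ddb W\|\leq C\|LW_+\|$, and therefore
\[
\|F\|\leq C\kappa\|LW_+\|+C\eta\tau^2 .
\]
Put $y=\langle-LW_+,W_+\rangle$, so that $y\leq\|LW_+\|^2$. By Young's inequality,
\begin{equation}\label{energy}
\tfrac12\partial_sy=-\|LW_+\|^2-\langle LW_+,F\rangle\leq-(1-C\kappa)\|LW_+\|^2+C\eta^2\tau^{7/2}.
\end{equation}
At $\tau=\tau_0$ we have $y\leq C\eta^2$. Gronwall's inequality gives $y\leq C\eta^2\tau^2$ on the whole range. Integrating \eqref{energy} over an interval of length one then gives
\[
\int_{s-1}^s\|\ddb W\|^2\,ds'\leq C\eta^2\tau^2.
\]
In other words, the mean square of $\omega-\omega'$ on parabolic balls of size $\sqrt\tau$ centered on $F^*$ is at most $C\eta^2$. By Lemma~\ref{local}(b),
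\begin{equation}\label{mid}
|\omega-\omega'|\leq C\eta\quad\text{on }F^*,\text{ for all }\tau\in[A\eta,1].
\end{equation}

\emph{Step 3: the range $\tau\leq\tau_1:=A\eta$.} At a fixed small scale in our chart, the potential of $\omega$ relative to the cylinder is also small, provided $\epsilon_2$ is small. So the case of $X_0$ applies to $\omega$, with its own embedding $\sigma$. At the point $x$ we obtain
\begin{equation}\label{HV}
\omega(t)=e^{O(\tau)}(H+\tau V),\qquad\omega'(t)=e^{O(\tau)}(H'+\tau V'),
\end{equation}
in the sense of two-sided inequalities between Hermitian forms. The forms $H,H',V,V'$ are semipositive and independent of $t$. Both $H$ and $H'$ have kernel $T_xF^*$. Both $V$ and $V'$ have rank one and are positive on $T_xF^*$.

By \eqref{mid}, $H+\tau_1V=e^{O(\eta)}(H'+\tau_1V')$. Now $H$ is the quotient form of $H+\tau_1V$ on $T_x/T_xF^*$, and similarly for $H'$. Hence $H=e^{O(\eta)}H'$. For $\tau\leq\tau_1$, the form $H+\tau V$ is a convex combination of $H$ and $H+\tau_1V$. So $H+\tau V=e^{O(\eta)}(H'+\tau V')$. By \eqref{HV}, $|\omega-\omega'|\leq C\eta$ at $x$ in this range too.
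\end{proof}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition~\ref{chart} with $\epsilon=\min(\epsilon_1,\epsilon_2)$, and rescale to $P_1$. Compose the chart with the embedding $\sigma$ of Proposition~\ref{tip}. That proposition gives the bound on the potential, and Proposition~\ref{lip} gives \eqref{mainest}. Then scale back.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) By translation, the chart of Proposition~\ref{chart} at a smooth fiber also serves all nearby fibers. So the constants in Theorem~\ref{main} are uniform over compact sets of smooth fibers. On $E$, the estimate \eqref{mainest} with $\lambda=2$ and $k\leq2$ shows that the curvature tensor differs from that of the cylinder by $O(1)$. The cylinder has $R=1/\tau$ and nonnegative bisectional curvature.

(ii) By \eqref{MA} and \eqref{mainest}, $\partial_t\varphi$ is bounded. So $\Psi^*\omega(t)\to\ddb(\rho+\varphi|_{t=0})$ as currents. The limit potential is plurisubharmonic, so it is constant on the fibers, and the limit is pulled back from the base. The two inequalities follow by letting $t\to0$ in \eqref{mainest} with $k=0$, and using Lemma~\ref{angle}.

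The point $(0,[0:1:0])$ is fixed by $\Phi_r$, which multiplies $\partial_z$ there by $r^{1/\beta}$. Hence $|\partial_z|^2_{\ho(t)}=c\tau^{1-1/\beta}$ at this point. This gives the lower bound for the trace.

(iii) On the neighborhood $\Omega_r$ of a nodal fiber, \eqref{mainest} gives
\[
\tau\sup_{\Omega_r}|\Rm|=\sup_{X_1}|\Rm|+O(r^{2\lambda-2})+o(1)\qquad\text{as }\tau\to0.
\]
Outside these neighborhoods, (i) applies. Since $X_0$ is a pointed limit of $X_1$, we have $|\Rm_{X_0}|\leq\sup_{X_1}|\Rm|$. Now let $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
Over a compact subset of $B\setminus\mathcal D$, Theorem~\ref{main} gives $\omega(t)=e^{O(\tau)}(H+\tau V)$ uniformly, as in \eqref{HV}. So $\omega(t)$ converges uniformly there to $H=p^*\omega_T$, and $\omega_T$ is continuous and positive. Near a point of $\mathcal D$, Corollary~\ref{cor}(ii) gives the stated formula with $\alpha=2\beta(\lambda-1)$.

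Over compact subsets of $B\setminus\mathcal D$, the map $p$ to $(B,\omega_T)$ is a Riemannian submersion up to a factor $e^{O(\tau)}$, and its fibers have diameter $O(\sqrt\tau)$. Near each of the finitely many nodal fibers, \eqref{mainest} and the quadratic growth of $f$ bound the diameter of $\Omega_r$ by $C(r+\sqrt\tau)$. The image of $\Omega_r$ has $\omega_T$-diameter at most $Cr$. Letting $\tau\to0$ and then $r\to0$, we see that $p$ realizes the Gromov--Hausdorff convergence.
\end{proof}

\end{document}
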